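# Equivariant motivic homotopy theory without tameness

Claude

*Autonomous unpublished manuscript*

**Abstract.** Heller, Krishna and Østvær proved that equivariant K-theory is motivically representable over a regular base, and proved homotopy purity for certain finite abelian groups. Later extensions to singular bases and to other groups require linearly reductive groups or stabilizers. We remove that requirement from representability, purity, gluing and the six operations. The results cover GLₙ over ℤ, all finite groups over ℤ, and every affine algebraic group in characteristic p.

## 1. Results

### Setting

Let S be a separated noetherian scheme and G a flat affine group scheme of finite type over S. G-schemes are separated and of finite type over S, except for some limits in §4. Morphisms, subschemes, modules and sections are equivariant unless stated otherwise. Unlabelled products are over S.

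Call a G-scheme *resolvable* if every coherent G-module on it is a quotient of a G-vector bundle. **Our only further hypothesis is that S is resolvable.** By [Th2], this holds for every G if S is the spectrum of a field or a Dedekind ring. It also holds for finite flat or split reductive G over any affine S. All G-quasi-projective S-schemes are then resolvable.

An *affine bundle* is an equivariant torsor under a G-vector bundle. Equivalently, it is φ⁻¹(1) for a surjection φ: W → 𝒪 of G-vector bundles.

For resolvable B, let Sm_B be the category of resolvable G-schemes smooth over B. Let H(B) be the ∞-category of presheaves of spaces on Sm_B that are excisive for equivariant Nisnevich squares and invert affine bundles. Let H•(B) be its pointed version. Let SH(B) be obtained from H•(B) by inverting the Thom spaces of G-vector bundles on S.

This is Hoyois's definition [Ho1]. He uses G-quasi-projective schemes, and all proofs below apply unchanged to that site. The source [HKØ] inverts only the projections X × 𝔸¹ → X. For finite constant groups of invertible order the two localizations agree: G-schemes are Nisnevich-locally affine, and affine bundles over affine G-schemes have sections by averaging.

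### The best previous results

* [HKØ, Theorem 1.1] represents equivariant K-theory over a **regular** base, assuming the resolution property. [HKØ, Theorem 1.3] proves purity for **finite abelian** groups of invertible order over perfect fields with enough roots of unity.
* Hoyois [Ho1] proved purity, gluing and the six operations for **tame** groups, which are in particular linearly reductive. For these groups he constructed a representable homotopy K-theory over singular bases [Ho2]. His bases need not be noetherian.
* Khan and Ravi [KR] extended this theory to scalloped stacks, whose local models still use linearly reductive groups. Borel-type theories exist for all groups, but they do not in general represent equivariant K-theory itself.

In characteristic p, a smooth linearly reductive group is an extension of a finite group of order prime to p by a torus. So these extensions exclude both GL₂ and ℤ/p, over 𝔽_p and over ℤ. I know of no earlier work that removes this restriction, although I could not search the literature.

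### New results

Let K^G(X) be the nonconnective K-theory of perfect complexes on [X/G]. Choose representatives A_λ of the isomorphism classes of affine bundles over S. For a finite set I of indices put A_I = ∏_{λ∈I} A_λ. Every resolvable X admits an affine bundle Y → X with Y an affine scheme (Lemma 2.2). Define

$$KH^G(X)=\operatorname*{colim}_I\ \big|K^G(Y\times A_I\times\Delta^\bullet)\big| .$$

For trivial G this is Weibel's homotopy K-theory. In Theorems A–D, B is any resolvable G-scheme.

**Theorem A (representability).** KH^G(X) is independent of Y, and KH^G is the motivic localization of the presheaf of spectra K^G on Sm_B. In particular it satisfies Nisnevich descent, and

$$KH^G_n(X)\cong[S^n\wedge X_+,\ \Omega^\infty KH^G]_{H_\bullet(B)}\qquad(n\ge0).$$

If X is regular, then K^G(X) ≃ KH^G(X). If B is regular, K^G is represented by an E∞-ring in SH(B).

**Theorem B (purity and blow-ups).** Let Z ⊂ X be a closed immersion in Sm_B, with complement U. Deformation to the normal cone gives a natural equivalence

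$$X/U\simeq \mathrm{Th}(N_{Z/X})\quad\text{in }H_\bullet(B).$$

If X̃ is the blow-up along Z, with exceptional divisor E, then Z ⊔_E (X̃/U) → X/U is an equivalence.

**Theorem C (gluing).** Let i: Z → B be a closed immersion with open complement j: U → B. Then i_\*: H•(Z) → H•(B) is fully faithful and preserves colimits. For every F in H•(B) there is a cofibre sequence

$$j_\sharp j^*F\to F\to i_*i^*F .$$

**Theorem D (six operations).** SH(B) is stable, satisfies gluing, and all Thom spaces are invertible in it. For G-projective f, the functor f_\* preserves colimits, satisfies base change and the projection formula, and commutes with g_♯ for smooth g. Hence SH is a six-functor formalism, with f_! defined for G-quasi-projective f. If such an f is smooth, then f_!(Th(T_f) ⊗ −) ≃ f_♯.

The last theorem shows that inverting only 𝔸¹ would not suffice.

**Theorem E.** Let G be a smooth affine group over an algebraically closed field k. Suppose that G⁰ is not a torus, or that char k divides |π₀G|. Then purity is false in the category of [HKØ].

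**Method and credit.** Linear reductivity is normally used to lift invariant sections. The new point is that every such lifting problem on an affine G-scheme becomes solvable after multiplying by an affine bundle *over the base S*, which does not change motivic homotopy types. With this in hand, §§3, 5 and 6 follow the strategies of Morel–Voevodsky [MV] and Hoyois [Ho1]. Lemma 2.2 is a form of the Jouanolou–Thomason trick. The exactness statement in §4 is related to Doi's total integrals for comodule algebras.

## 2. Lifting without linear reductivity

### Standard facts

We use the algebraic stacks [X/G] freely. Thus étale loci are invariant, and invariant opens have invariant closed complements. Quasi-coherent modules are unions of coherent submodules, and a separated étale map is an open immersion followed by a finite map [LMB, 15.4, 16.5].

If X is resolvable and Y → X has a relatively ample G-line bundle, then Y is resolvable. This covers quasi-affine maps, étale maps, projective bundles and blow-ups.

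Resolvable schemes are also closed under fibre products. Indeed, by the Totaro–Gross theorem [Gr], X is resolvable exactly when [X/G] is quasi-affine over some BGLₙ. The maps [X ×_B Y/G] → [X/G] ×_ℤ [Y/G] and BGLₙ × BGLₘ → BGLₙ₊ₘ are affine.

An *étale neighbourhood* of a closed subscheme C ⊂ X is an étale map V → X that is an isomorphism over C. It defines a Nisnevich square, and a sieve generated by V and X∖C. Excision always includes the condition F(∅) ≃ ∗. By Voevodsky's theorem [AHW, 3.2.5], excision is equivalent to descent, and hence to this condition together with locality for these sieves.

Colimits of presheaves are universal. This gives two principles.

* **(L1)** A map F → F′ is a motivic equivalence if its pullback to every representable over F′ is one.
* **(L2)** For F → X and an affine bundle Y → X, the map F ×_X Y → F is a colimit of affine bundles. So F → X is a motivic equivalence if and only if its pullback to Y is one.

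### The lifting lemmas

**Lemma 2.1.** Let X be resolvable, M → N a surjection of quasi-coherent G-modules, and n an invariant section of N. Then n lifts to an invariant section of M after pullback to some affine bundle over X.

*Proof.* The map M ×_N 𝒪 → 𝒪 is surjective, and remains so on some coherent submodule. So there is a G-vector bundle W → M ×_N 𝒪 such that φ: W → 𝒪 is surjective. The tautological section of W over φ⁻¹(1) gives the lift. ∎

**Lemma 2.2.** Every resolvable X admits an affine bundle Y → X with Y an affine scheme.

*Proof.* Choose a finite cover of X by affine opens U_r, not necessarily invariant. Let J_r be ideals defining their complements, so that ⊕J_r → 𝒪_X is surjective.

The map π: X → [X/G] is affine, so π_\* is exact and commutes with base change. Apply Lemma 2.1 to π_\*(⊕J_r) → π_\*𝒪_X and the section 1. We obtain an affine bundle a: Y → X and ordinary functions f_r ∈ Γ(Y, J_r𝒪_Y) with Σf_r = 1.

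Each Y_{f_r} is a principal open of the affine scheme a⁻¹(U_r), so it is affine. Since the f_r generate the unit ideal of Γ(Y, 𝒪), the scheme Y is affine. ∎

We say that something holds **after taming** if it holds after base change of all the data along some affine bundle A → S. Finitely many tamings combine into one by taking their product. Taming preserves affineness, and X × A → X is an affine bundle.

**Lemma 2.3.** Let f: X → S be affine and equivariant, not necessarily of finite type. Let M → N be a surjection of quasi-coherent G-modules on X, and E a G-vector bundle on X. Any map E → N lifts to M after taming.

*Proof.* Apply Lemma 2.1 on S to the surjection f_\*(E^∨ ⊗ M) → f_\*(E^∨ ⊗ N), and use base change for f_\*. ∎

In particular, an affine bundle over an affine G-scheme acquires a section after taming, and so becomes a vector bundle.

**Lemma 2.4.** Let X be affine and V an étale neighbourhood of C ⊂ X. After taming, V contains an affine open neighbourhood of C.

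*Proof.* Embed V as an open subscheme of a finite X-scheme V̄. Then C is closed in V̄ and disjoint from V̄∖V. So the ideal of V̄∖V surjects onto 𝒪_C. After taming, 1 lifts to an invariant element f of this ideal. Take V̄_f. ∎

**Lemma 2.5.** Let P → X be a smooth map of affine G-schemes. Let Z ⊂ X be closed, and let T ⊂ P_Z be closed and étale over Z. After taming, there is a locally closed X′ ⊂ P, étale over X, with X′_Z = T.

*Proof.* Let J be the ideal of T in P. The linear map d: J → Ω_{P/X}|_T is surjective because T → X is unramified. After taming, the restriction map Ω_{P/X} → Ω_{P/X}|_T lifts to σ: Ω_{P/X} → J.

Let W ⊃ T be the zero scheme of σ. Locally W is cut out by functions whose differentials form a basis of Ω_{P/X} along T. So W → X is étale along T, and we replace W by its étale locus. Now T → W_Z is a closed immersion of étale Z-schemes, hence is also open. Remove W_Z∖T from W. ∎

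**Proposition 2.6.** Let X be affine and Z ⊂ X closed. Each of the following holds after taming.

1. If P → X is smooth and affine, a given section over Z extends over an affine étale neighbourhood of Z.
2. If X and Z are smooth over B, some affine étale neighbourhood of Z retracts onto Z over B.
3. A given affine étale Z-scheme T is X′_Z for some étale X′ → X.
4. Suppose r: X → Z is a retraction that is smooth along Z. Then some open neighbourhood of Z in X is, over Z, an étale neighbourhood of the zero section of N_{Z/X}.

*Proof.* (1) Apply Lemma 2.5 to the image of the section, and then Lemma 2.4.

(2) Apply (1) to X ×_B Z → X and the diagonal section. Taming replaces B, X and Z simultaneously by their products with A, so the result is a retraction onto Z × A.

(3) Since S is resolvable and T is affine, T is a closed subscheme of a G-vector bundle V over S. Apply Lemma 2.5 with P = V × X.

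(4) Let J be the ideal of Z. After taming, r\*(J/J²) → J/J² lifts to J. This defines a Z-morphism h: X → N_{Z/X} that sends Z to the zero section and induces the identity on normal bundles. So h is étale along Z. Restrict to its étale locus and remove the closed set h⁻¹(0)∖Z. ∎

## 3. Proof of Theorem B

Let D be the deformation space of (X, Z), the spectrum of the extended Rees algebra. It is smooth over B × 𝔸¹ and contains Z × 𝔸¹. Its fibres at 1 and 0 give maps

$$X/(X\smallsetminus Z)\longrightarrow D/(D\smallsetminus Z\times\mathbb A^1)\longleftarrow \mathrm{Th}(N_{Z/X}).\tag{1}$$

These are natural for cartesian maps of smooth pairs and for base change in B. Call (X, Z) *good* if both maps and the blow-up map of Theorem B are equivalences.

Let X′ → X be an affine bundle or an étale neighbourhood of Z, and let Z′ be the preimage of Z. Deformation spaces, normal bundles and blow-ups commute with this flat base change. So each term of (1), and each of Z, E and X̃/U, changes by an equivalence. This follows from invariance under affine bundles in the first case and from excision in the second. Therefore (X′, Z′) is good if and only if (X, Z) is.

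The zero section of a vector bundle V → Z is good. Here D = V × 𝔸¹, which settles (1). Also Z → V and E → Ṽ are zero sections of vector bundles, hence equivalences. So Z ⊔_E Ṽ ≃ V, and collapsing U gives the blow-up statement.

Now take any pair. By Lemma 2.2 we may assume X is affine. By Proposition 2.6(2) we may also assume that X retracts onto Z. The retraction is smooth along Z, since its differential is surjective there. Proposition 2.6(4) then reduces us to the zero section of N_{Z/X}. ∎

## 4. Proof of Theorem A

Call a presheaf of spectra *h-invariant* if it inverts affine bundles.

### Step 1. KH^G is the universal h-invariant presheaf under K^G

Let Aff ⊂ Sm_B be the full subcategory of affine schemes. Right Kan extension from Aff preserves h-invariance: an affine bundle, restricted to a map of presheaves on Aff, is a colimit of affine bundles between affine schemes. By Lemma 2.2, equivalences of h-invariant presheaves are detected on Aff. So restriction identifies the h-invariant presheaves on Sm_B with those on Aff.

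For a presheaf F on Aff, put

$$\Phi F=\operatorname*{colim}_I|F(-\times A_I\times\Delta^\bullet)|.$$

The presheaf |F(− × Δ•)| is 𝔸¹-invariant, so it inverts vector bundle projections. By Lemma 2.3, ΦF is h-invariant. If F is already h-invariant, then F ≃ ΦF.

It follows that one of the two natural maps ΦF → ΦΦF is an equivalence. So is the other, since interchanging the two sets of factors exchanges them. Hence Φ is the localization onto h-invariant presheaves [Lu, 5.2.7.4]. This proves the claim, including functoriality and independence of Y.

It remains to prove Nisnevich descent.

### Step 2. Squares with affine maps

Put A_∞ = lim_I A_I. The basic observation is:

> (∗) If X′ is affine over A_∞, taking invariant global sections is exact on quasi-coherent G-modules on X′.

Indeed, Lemma 2.3 lifts a given invariant section over some X′ × A_λ. The projection X′ × A_λ → X′ has a section, given by A_∞ → A_λ.

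So for affine X, the stack [X × A_∞/G] has affine diagonal, the resolution property and cohomological dimension zero. On such a stack, D_qc is compactly generated and its compact objects are the perfect complexes [HR, §8]. K-theory satisfies Nisnevich excision on stacks with these last two properties [HK].

Perfect complexes, and hence K-theory, commute with cofiltered limits of quasi-compact quasi-separated stacks along affine maps. Thus, for affine X,

$$KH^G(X)=|K([X\times A_\infty\times\Delta^\bullet/G])|.$$

So KH^G is excisive for Nisnevich squares of affine schemes. By Lemma 2.2 and h-invariance, it is excisive for all Nisnevich squares whose maps are affine. These squares are stable under base change and passage to diagonals. By Voevodsky's theorem, KH^G is a sheaf for the topology t that they generate.

### Step 3. A henselian lemma

This step adapts the arguments around Luna's fundamental lemma in [AHR].

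Let X be affine and V an étale neighbourhood of C ⊂ X. Let R_∞ be the ring of invariant functions on X × A_∞, and J_∞ the ideal of those vanishing on C × A_∞. Let (R₀, J₀) be the henselization of this pair. Put

$$X^h=(X\times A_\infty)\times_{\operatorname{Spec}R_\infty}\operatorname{Spec}R_0=\operatorname{Spec}R,$$

and let J ⊂ R be the ideal of the preimage of C. By flat base change, R^G = R₀ and J^G = J₀.

**Claim.** V has a section over X^h.

First, every nonempty invariant closed subset of X^h meets V(J). Otherwise, by (∗), its ideal would contain an element of 1 + J₀, and such elements are units.

Embed V as an open subscheme of a finite X-scheme, and let Spec R̄ be the pullback of the latter to X^h. The copy of C in V defines an invariant idempotent e ∈ R̄/JR̄.

By Cayley–Hamilton, every b ∈ R̄^G satisfies an equation

$$b^n=\sum_{r<n}a_rb^r,\qquad a_r\in R,$$

with a_r ∈ J if b ∈ JR̄. The map (a_r) ↦ Σa_r b^r is linear and equivariant. By (∗), we may choose the a_r in R₀, respectively in J₀.

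So R̄^G is integral over R₀, and (JR̄)^G lies in the radical of J₀R̄^G. Therefore (R̄^G, (JR̄)^G) is a henselian pair. Its quotient ring is (R̄/JR̄)^G by (∗), so e lifts to an invariant idempotent of R̄.

Let V′ ⊂ Spec R̄ be the corresponding open and closed subscheme. The part of V′ outside the pullback of V has closed invariant image in X^h. This image misses V(J), so it is empty. Hence V′ is finite étale over X^h. Its degree is 1 along V(J), and therefore everywhere. This proves the claim.

### Step 4. All squares

Let ℛ be the sieve of a Nisnevich square (X∖C, V) over X. We must show that KH^G(X) ≃ KH^G(ℛ). By (L2) and h-invariance, we may pull back along affine bundles. So assume X is affine.

The section in Step 3 is defined at a finite stage of the limits involved. We therefore obtain:

* a finite set I and an invariant map Y = X × A_I → Spec Q, with Q a finitely generated subring of R_∞;
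* an ideal 𝔞 ⊂ Q whose elements vanish on C × A_I;
* an affine étale neighbourhood Spec Q′ of V(𝔞) such that Y ×_Q Q′ → X lifts to V.

Thus ℛ ×_X Y contains the pullback of the Nisnevich cover {Spec Q′, Spec Q∖V(𝔞)}. The Nisnevich topology on ordinary affine schemes is generated by squares of affine schemes [AHW, 2.3.2]. So ℛ ×_X Y is a t-covering sieve, and Step 2 applies.

This proves descent. Together with Step 1, it shows that KH^G is the motivic localization of K^G. The formula for KH^G_n follows from the Yoneda lemma.

### Step 5. Regular schemes

On regular resolvable schemes, K^G agrees with the K-theory of G-vector bundles and with that of coherent G-modules. The latter inverts affine bundles [Th1, 4.1, 5.7]. So K^G(X) ≃ KH^G(X) for regular X.

For stable representability we use the periodic-module argument of [Ho2]. Let B be regular, so that K^G is an E∞-algebra in the stabilization of H(B). For a G-vector bundle V on S, its Koszul class gives a module map

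$$\beta_V:K^G\otimes\mathrm{Th}(V)\to K^G.$$

By dévissage, the adjoint K^G → Hom(Th(V), K^G) is an equivalence.

Let 𝒟 be the symmetric monoidal localization of K^G-modules at all β_V. We have just seen that K^G is local. The functor H•(B) → 𝒟 sends each Th(V) to the unit, so it factors through SH(B). The right adjoint 𝒟 → SH(B) sends the unit to an E∞-ring, which represents K^G by adjunction. ∎

## 5. Proof of Theorem C

Let 𝒫(B) be the category of presheaves of spaces on Sm_B with F(∅) ≃ ∗. Weakly contractible colimits in 𝒫(B) are computed objectwise. So the functor i_\*: 𝒫(Z) → 𝒫(B), given by i_\*F(X) = F(X_Z), preserves them.

### Step 1. i_\* preserves motivic equivalences

Consider the maps that i_\* sends to motivic equivalences. This class is closed under two-out-of-three, cobase change and weakly contractible colimits. It is then closed under coproducts, and so under all colimits. It therefore suffices to treat affine bundles and sieves of Nisnevich squares. By (L1) and (L2), we may pull their images back to an affine X ∈ Sm_B, and we may tame.

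For an affine bundle, the pullback is the presheaf over X given by

$$Y\mapsto\operatorname{Hom}_{X_Z}(Y_Z,P),$$

where P → X_Z is an affine bundle. After taming, P is a vector bundle. Scalar multiplication then contracts this presheaf onto X.

For a sieve, the pullback consists of those Y → X for which Y_Z lies in the sieve of a Nisnevich square (X_Z∖C, V) over X_Z. After taming, we may shrink V to be affine by Lemma 2.4. We may then write V = V′_Z with V′ étale over X, by Proposition 2.6(3). The pullback sieve contains the Nisnevich cover {X∖C, V′}, so it is covering.

The functor i_\* also preserves local objects. Hence it commutes with motivic localization, and i_\*: H(Z) → H(B) preserves weakly contractible colimits. Its pointed version preserves all colimits.

### Step 2. The gluing square

We show that

$$F\sqcup_{j_\sharp j^*F}U\to i_*i^*F\tag{2}$$

is an equivalence for every F ∈ H(B). For pointed F, this is the asserted cofibre sequence. Both sides preserve weakly contractible colimits. By Lemma 2.2, we may therefore take F to be represented by an affine X, possibly empty.

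By Step 1, it suffices to treat the presheaf map X ⊔_{X_U} U → i_\*X_Z. Pull it back along a map Y → i_\*X_Z with Y affine. Such a map is a section s over Y_Z of the smooth affine map P = X ×_B Y → Y. The pullback is the following presheaf over Y:

$$\Psi(P,s)(Y')=\begin{cases}\{Y\text{-maps }Y'\to P\text{ extending }s\}&\text{if }Y'_Z\ne\emptyset,\\ *&\text{if }Y'_Z=\emptyset.\end{cases}$$

We must show that Ψ(P, s) → Y is a motivic equivalence. We use two observations, both stable under base change in Y.

**(a)** An étale map (P′, s′) → (P, s) induces a Nisnevich-local isomorphism on Ψ.

Indeed, given Y′ → P extending s, the étale map Y′ ×_P P′ → Y′ has a section over Y′_Z. Removing the rest of the fibre over Y′_Z gives an étale neighbourhood on which the map lifts. Two lifts agree on an open neighbourhood of Y′_Z. On Y′∖Y′_Z, both presheaves are a point.

**(b)** For a vector bundle N → Y, scalar multiplication contracts Ψ(N, 0) onto Y.

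After taming, s extends over an affine étale neighbourhood Y₁ of Y_Z, by Proposition 2.6(1). After further taming, Proposition 2.6(4) gives an open neighbourhood of the extended section with an étale map to its normal bundle.

By (a) and (b), Ψ(P, s) → Y becomes an equivalence over every object mapping to Y₁. It is an isomorphism over Y∖Y_Z. By (L1) it is an equivalence over a Nisnevich covering sieve of Y, and hence is an equivalence.

### Step 3. Full faithfulness

Apply (2) to F = i_\*F′. Since j\*i_\*F′ is final, i_\* sends the counit i\*i_\*F′ → F′ to an equivalence. So it suffices to show that i_\* is conservative. This follows if every T ∈ Sm_Z is, up to motivic equivalence, a retract of some X_Z.

Choose an affine bundle B′ → B with B′ affine, and put Z′ = Z ×_B B′. By Lemma 2.2, we may assume T is affine and smooth over Z′. Embed T as a closed subscheme of V × Z′, with V a G-vector bundle over S.

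After taming, T is a retract of an affine étale (V × Z′)-scheme, by Proposition 2.6(2). After further taming, that scheme lifts to an étale (V × B′)-scheme, by Proposition 2.6(3). ∎

## 6. Proof of Theorem D

### Formal properties

On H•, smooth base change and the projection formula for f_♯ hold on representables, and hence in general. For a closed immersion i, Theorem C says that i\* is essentially surjective and that i_\*i\*F ≃ F ∧ (B/U). So i_\* satisfies base change and the projection formula, and commutes with g_♯.

By the universal property of inversion [Ro],

$$SH(B)=H_\bullet(B)\otimes_{H_\bullet(S)}SH(S).$$

The adjunctions f_♯ ⊣ f\* and i\* ⊣ i_\* are H•(S)-linear and preserve colimits. So they pass to SH, along with gluing and the properties above. The category SH(B) is stable because Th(𝔸¹) ≃ S¹ ∧ 𝔾ₘ is invertible.

For an affine bundle a, we have a_♯a\* ≃ id, so a\* is conservative. It preserves internal Homs by the projection formula. Hence it detects invertibility.

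By Lemmas 2.2 and 2.3, any vector bundle on B becomes a direct summand of a bundle from S after pullback along affine bundles. So all Thom spaces are invertible.

### Projective bundles

Let p: P = ℙ(E) → B be the bundle of lines in E, which we may assume has positive rank. Let δ be the diagonal of P over B, and put τ = pr₁♯δ_\*. By gluing, purity and the projection formulas, τ ≃ Th(T_p) ⊗ −. Restriction to the diagonal defines

$$\varepsilon_N:\ p^*p_\sharp N\simeq \mathrm{pr}_{1\sharp}\mathrm{pr}_2^*N\longrightarrow\tau N .$$

This map is SH(B)-linear. It is compatible with base change and with g_♯.

**Lemma 6.1.** There are L ∈ SH(P) and η: 1 → p_♯L such that ε_L ∘ p\*η is an equivalence.

*Proof.* We use Voevodsky's Segre collapse map, as Hoyois does in [Ho1, §5]. Put

$$F=E\otimes E^\vee,\quad F_0=\ker(\mathrm{tr}),\quad Q=\mathbb P(F),\quad Q_0=\mathbb P(F_0).$$

For a closed subscheme W ⊂ Q, let

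$$M(W)=\operatorname{cofib}\big(Q_0/(Q_0\smallsetminus W)\to Q/(Q\smallsetminus W)\big).$$

The object M(Q) = Q/Q₀ is invertible, since it becomes Th(F₀) on the affine bundle of splittings of the trace.

Let Y = P ×_B ℙ(E^∨) ⊂ Q be the Segre embedding, with normal bundle ν. The intersection Y₀ = Y ∩ Q₀ is a hyperplane bundle in Y → P. So it is smooth, and the intersection is transverse. Naturality of purity gives M(Y) ≃ p_♯L′, where

$$L'=\operatorname{cofib}\big(\mathrm{Th}(\nu|_{Y_0})\to\mathrm{Th}(\nu)\big)\in SH(P).$$

Let η′: M(Q) → M(Y) ≃ p_♯L′ be the collapse map.

Now base change to P. Let Λ ⊂ Y_P be the preimage of the diagonal of P ×_B P. It is the linear subbundle ℙ(F′) ⊂ Q_P, where F′ = 𝒪(−1) ⊗ E^∨.

By gluing, ε_{L′} is the map that collapses the parts of the two Thom spaces lying over the complement of Λ. Purity is natural for the open immersion Q_P∖Λ → Q_P. So ε_{L′} is identified with the collapse M(Y_P) → M(Λ).

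Consequently ε_{L′} ∘ p\*η′ is the collapse M(Q_P) → M(Λ). Its fibre is the cofibre of

$$\big(\mathbb P(F_0)\smallsetminus\mathbb P(F_0\cap F')\big)_+\longrightarrow\big(\mathbb P(F)\smallsetminus\mathbb P(F')\big)_+ .$$

The trace is surjective on F′, so F₀/(F₀ ∩ F′) = F/F′. Linear projection makes both schemes affine bundles over ℙ(F/F′), compatibly with the inclusion. The cofibre is therefore zero.

Tensoring L′ and η′ with M(Q)⁻¹ gives L and η. ∎

In particular τL ≃ 1. Put ρ(N) = p_♯(L ⊗ N). Then ε gives a map e: p\*ρ → id, and η gives a map u: id → ρp\*. We check that both triangle composites are equivalences.

The composite p\* → p\*ρp\* → p\* is (ε_L ∘ p\*η) ⊗ p\*(−), by linearity. It is an equivalence by Lemma 6.1.

For the other composite, put N′ = L ⊗ N. The maps p_♯(L ⊗ ε_{N′}) and p_♯(ε_L ⊗ N′) both have source p_♯L ⊗ p_♯N′. By the projection formulas, each is identified, up to an equivalence of its target, with

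$$(p\times_B p)_\sharp\big(L\boxtimes N'\to\delta_*\delta^*(L\boxtimes N')\big).$$

So ρN → ρp\*ρN → ρN is identified with p_♯((ε_L ∘ p\*η) ⊗ N′), which is an equivalence.

It follows that e is the counit of an adjunction p\* ⊣ ρ. In other words, ε induces

$$p_\sharp\simeq p_*\tau.$$

Thus p_\* preserves colimits. The compatibilities of ε show that p_\* satisfies base change and the projection formula, and commutes with g_♯. A G-projective map is a closed immersion followed by a projective bundle, so the same holds for all G-projective maps.

### Exceptional functors

We apply the extension theorem of Liu–Zheng, in the form [Ma, A.5.10]. Its geometric input is two classes of maps j and p, each stable under composition, base change and cancellation, whose composites pj are closed under composition. It requires that j_♯ and p_\* satisfy base change and projection formulas and commute in cartesian squares, and that p_\* has a right adjoint. It produces a six-functor formalism with (pj)_! = p_\*j_♯.

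Take open immersions and G-projective maps. Over resolvable schemes, their composites are exactly the maps with a relatively ample G-line bundle, so the geometric conditions hold. The conditions on the functors were proved above.

Finally, f_! commutes with g_♯, because p_\* and j_♯ do. For smooth G-quasi-projective f with diagonal δ, this gives

$$f_\sharp\simeq f_\sharp\,\mathrm{pr}_{2!}\,\delta_*\simeq f_!\,\mathrm{pr}_{1\sharp}\,\delta_*\simeq f_!(\mathrm{Th}(T_f)\otimes-).\qquad∎$$

## 7. Proof of Theorem E

If G⁰ is not a torus, G contains a subgroup Γ ≅ 𝔾ₐ. Otherwise, lift an element of order p = char k from π₀G and take its unipotent part. A suitable power generates a subgroup Γ ≅ ℤ/p.

In either case, let Γ act on ℙ¹ by translations. Put

$$X=G\times^\Gamma\mathbb P^1,\qquad Z=G\times^\Gamma\{\infty\}.$$

These are smooth G-schemes. The group Γ acts trivially on the tangent line at ∞, so N_{Z/X} = Z × 𝔸¹.

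Fix a prime ℓ ≠ char k and consider the presheaf

$$Y\mapsto R\Gamma_{\text{ét}}(Y^\Gamma,\mathbb Z/\ell).$$

Taking fixed points preserves étale maps, by uniqueness of infinitesimal lifts. So it preserves Nisnevich squares. It also commutes with − × 𝔸¹. This presheaf therefore defines a cohomology theory on the category of [HKØ].

Over each Γ-fixed point of G/Γ, the group Γ acts on the fibre ℙ¹ by nontrivial translations. So X^Γ and Z^Γ have the same underlying space, which is nonempty. The reduced degree-zero cohomology of X/(X∖Z) is therefore

$$H^0_{Z^\Gamma}(X^\Gamma,\mathbb Z/\ell)=H^0(Z^\Gamma,\mathbb Z/\ell)\neq0 .$$

That of Th(N_{Z/X}) is

$$H^0_{Z^\Gamma\times0}(Z^\Gamma\times\mathbb A^1,\mathbb Z/\ell)=0.$$

The two objects are not isomorphic. ∎
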